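\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[Local boundary rigidity and finite jet determination]{Local boundary rigidity and finite jet determination at any point of finite type}
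\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Burns--Krantz theorem for germs of holomorphic maps at smooth pseudoconvex boundary points of finite type in $\C^{n+1}$, $n\geq1$. The maps are defined only near the point and need not extend to the boundary. The unique continuation step of the proof also shows that smooth CR diffeomorphisms of a smooth, holomorphically nondegenerate hypersurface of finite type are determined by a finite jet at one point.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\C^{n+1}$ be a domain whose boundary is smooth near $p\in\partial\Omega$. By a \emph{germ of a self-map of $\Omega$ at $p$} we mean a holomorphic map $f:U\cap\Omega\longrightarrow\overline\Omega$, where $U$ is a neighbourhood of $p$ and $U\cap\Omega$ is connected. We ask whether a germ that agrees with the identity to high order at $p$ must be the identity. In other words, we ask whether boundary rigidity is a local property of $\partial\Omega$.\medskip

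For self-maps of the whole domain, Burns--Krantz \cite{BK} showed that $f(q)=q+o(|q-p|^3)$ forces $f=\id$ when $\Omega$ is bounded and strongly pseudoconvex. Huang \cite{Hu} treated bounded convex domains of finite type, Zimmer \cite{Zi} removed the type assumption, and Lou--Qiao--Wang--Zhong \cite{LQWZ} recently reached the exponent $3$ for convex domains with $C^{1,\alpha}$ boundary. Germs behave differently, since they cannot be iterated indefinitely or compared with global extremal maps. In one variable the question has a negative answer: for every $m\geq2$, the map $\zeta+\zeta^m$ is a germ of a self-map of the upper half-plane at $0$. In higher dimensions, Baracco--Zaitsev--Zampieri \cite{BZZ} obtained a positive answer at strongly pseudoconvex points. At a weakly pseudoconvex point there may be no convexifying coordinates and no holomorphic support function, and to our knowledge the question has been open there.\medskip

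We answer it at every pseudoconvex point of finite type.

\begin{theorem}\label{T:germ}
Suppose $\Omega\subset\C^{n+1}$, $n\geq1$, is a domain whose boundary is smooth and pseudoconvex near a point $p$ of finite D'Angelo type. Then there is an integer $m$, depending only on the germ of $\partial\Omega$ at $p$, such that every germ $f$ of a self-map of $\Omega$ at $p$ with
\[
f(q)=q+O(|q-p|^m)\qquad\text{as }\Omega\ni q\to p
\]
is the identity.
\end{theorem}

\begin{remark}
The proof uses only pseudoconvexity, finite commutator type, and the fact that the Levi determinant vanishes to finite order at $p$. The last condition cannot be omitted, as $(z_1,z_2+z_2^m,w)$ on $\{\re w>|z_1|^2\}$ shows. For maps defined on all of $\Omega$, the theorem reduces to the statement attributed to Burns and Krantz in \cite[Conjecture~1.3]{Zi}. Our $m$ is large, and we do not know whether the contact $o(|q-p|^3)$ suffices for germs.
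\end{remark}

The plan of the proof resembles that of Sarkar's localization theorem for the Kobayashi distance \cite{Sa}. He takes a pointwise comparison between a local and a global object, namely Royden's lemma, and integrates it along an almost-geodesic. The error decays exponentially along the curve, so its total is harmless. Our pointwise comparison is a Levi polynomial inequality, which fails near weakly pseudoconvex points. We integrate it along the boundary of an \emph{almost stationary} disc, against a weight that makes the error exponentially small in a free parameter. None of the theorems of \cite{Sa} is needed. Stationary discs are due to Lempert \cite{Le}, and those whose lifts have poles of higher order to Bertrand--Della Sala \cite{BD}. The integration shows that $f-\id$ vanishes to infinite order in an approach region, and a unique continuation argument finishes the proof.

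\subsection*{An application to CR maps}
The unique continuation argument also applies to the problem of finite jet determination, surveyed in \cite{LM}. Baouendi--Mir--Rothschild \cite{BMR} proved that \emph{formal} equivalences of a holomorphically nondegenerate hypersurface of finite type are determined by a finite jet. For smooth CR diffeomorphisms this determines only the Taylor series. Determination of the map itself is known for finitely nondegenerate hypersurfaces, by Ebenfelt \cite{Eb} and Kim--Zaitsev \cite{KZ}. It is also known for certain perturbations of polynomial models, by Bertrand--Della Sala \cite{BD} and Bertrand--Della Sala--Lamel \cite{BDL}. We obtain it under the hypotheses of the formal theorem (see Definition~\ref{D:type}), without pseudoconvexity.

\begin{theorem}\label{T:jet}
Suppose $M\subset\C^{n+1}$, $n\geq1$, is a smooth real hypersurface which is of finite commutator type and holomorphically nondegenerate at $p$. Then there is an integer $m$ such that, for any smooth real hypersurface $M'\subset\C^{n+1}$, two germs at $p$ of smooth CR diffeomorphisms $M\to M'$ with the same $m$-jet at $p$ coincide.
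\end{theorem}

The new ingredient is the following uniqueness theorem.

\begin{theorem}\label{T:flat}
Suppose $M\subset\C^{n+1}$, $n\geq1$, is a smooth real hypersurface which is holomorphically nondegenerate at $p$ and contains no complex hypersurface through $p$. If a germ of a smooth CR map $H:(M,p)\to(M,p)$ has the same Taylor series as the identity, then $H=\id$.
\end{theorem}

\begin{corollary}\label{C:jet}
The conclusion of Theorem~\ref{T:jet} holds at every point of finite D'Angelo type of a smooth real hypersurface in $\C^{n+1}$, $n\geq1$.
\end{corollary}

\section{Preliminaries}
\subsection{Notations and conventions}
\begin{itemize}
\item Smooth means $C^\infty$. A smooth function is \emph{flat} if its Taylor series at $0$ vanishes. The letters $c,C$ denote positive constants that may change from line to line.
\item $\D$ is the unit disc, $\T=\partial\D$, and $D^+_\delta=\{|\zeta|<\delta,\ \im\zeta>0\}$. Trigonometric polynomials on $\T$ are identified with Laurent polynomials in $\zeta$.
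\item We take $p=0$ and write $q=(z,w)\in\C^n\times\C$ and $v=\im w$. Near $0$ we have $M=\{\rho=0\}$ and $\Omega=\{\rho<0\}$, where
\[
\rho=R(z,v)-\re w,\qquad R(0)=0,\quad dR(0)=0 .
\]
\item We put
\[
a=-2\rho_w=1+iR_v,\quad \beta_j=\rho_{z_j}/\rho_w,\quad L_j=\partial_{z_j}-\beta_j\partial_w,\quad \cL_{ij}=\bar L_j\beta_i .
\]
The Levi matrix in the frame $L_1,\dots,L_n$ is $\rho_w\cL$, and $\Lambda=\det(\rho_w\cL)$ is the Levi determinant. These functions depend only on $(z,v)$, which we use as coordinates on $M$.
\end{itemize}

\begin{definition}\label{D:type}
$M$ is of {\bf finite commutator type} at $0$ if the coordinates above can be chosen so that
\begin{equation}\label{E:normal}
R(z,0)=P(z)+O(|z|^{\tau+1}),
\end{equation}
where $P$ is a homogeneous polynomial of degree $\tau\geq2$ that is not pluriharmonic. It is {\bf holomorphically nondegenerate} at $0$ if no nonzero holomorphic vector field with formal power series coefficients is formally tangent to $M$.
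\end{definition}

Finite D'Angelo type implies both properties; see \cite[Chapters~IV and~XI]{BER}. We use holomorphic nondegeneracy through the following standard consequence:
\begin{equation}\label{E:minor}
\text{some $n+1$ of the vectors $\bar L^\alpha(\beta,1)$ have a determinant that is not flat.}
\end{equation}
Indeed, write the formal equation of $M$ as $\bar w=\sum_\alpha\Theta_\alpha(z,w)\bar z^\alpha$. A formal holomorphic field is tangent if and only if it annihilates every $\Theta_\alpha$, so the $d\Theta_\alpha$ have generic rank $n+1$. In the coordinates $(z,w,\bar z)$ of the complexification, $\bar L_j=\partial_{\bar z_j}$ and $(\beta,1)$ is a unit multiple of $\sum\bar z^\alpha d\Theta_\alpha$. Setting $\bar z=0$ gives \eqref{E:minor}.

We shall quote three results.
\begin{enumerate}
\item[(A)] (Nicoara \cite{Ni}.) If $M$ is smooth, pseudoconvex and of finite D'Angelo type at $0$, then $\Lambda$ is not flat.
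\item[(B)] (Tr\'epreau \cite{Tr}; see \cite[Chapters~VII and~VIII]{BER}.) If $M$ contains no complex hypersurface through $0$, then the smooth CR functions on a given neighbourhood of $0$ extend holomorphically to a common side of $M$ near $0$, smoothly up to $M$.
\item[(C)] (Baouendi--Mir--Rothschild \cite{BMR}.) If $M$ is smooth, of finite commutator type and holomorphically nondegenerate at $0$, then there is $m$ such that the identity is the only formal holomorphic self-map of $(M,0)$ having the $m$-jet of the identity.
\end{enumerate}

\section{Proofs of the main results}

The following lemma goes back to Huang--Krantz \cite{HK} and Baouendi--Rothschild \cite{BR}. We recall the proof because our functions are not continuous up to the boundary.\medskip

\noindent{\bf Local Hopf Lemma.}
{\it Let $s$ be bounded and holomorphic in $D_\delta^+$, with $\re s\geq0$ almost everywhere on $(-\delta,\delta)$. If $s(iy)=O(y^N)$ as $y\downarrow0$ for every $N$, then $\re s=0$ almost everywhere on an interval about $0$.}

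\begin{proof}
Let $u$ be the boundary function of $\re s$ on $(-\delta,\delta)$, extended by zero. The difference between $\re s$ and the Poisson integral of $u$ extends harmonically across the interval and is odd in $y$. Hence $F_0(t)=\int u(x)(x^2+t)^{-1}dx$ has a convergent asymptotic series $\sum a_jt^j$ as $t\downarrow0$. Put $F_j(t)=\int u(x)x^{-2j}(x^2+t)^{-1}dx$. By monotone convergence and the identity $tF_{j+1}(t)=F_j(0)-F_j(t)$, we get inductively
\[
\int u(x)x^{-2j-2}\,dx=(-1)^ja_j\leq C\delta_1^{-2j}
\]
for some $\delta_1>0$. Since $u\geq0$, it vanishes almost everywhere on $(-\delta_1,\delta_1)$.
\end{proof}

The next lemma attaches half-discs to a submanifold that may fail to be totally real at the origin.

\begin{lemma}\label{L:half}
Let $\Phi$ be a smooth map from a neighbourhood of $0\in\R^N$ to $\C^N$ with $\Phi(0)=0$, and let $\mathcal E\subset\R^N$ be compact. Suppose $x\mapsto\det D\Phi(xe)$ vanishes to order exactly $k\geq0$ at $0$ for each $e\in\mathcal E$. Then for every integer $B\geq k+2$ there are $\delta>0$ and holomorphic maps $\Psi_e:D_\delta^+\to\C^N$ of class $C^1$ on the closure, continuous in $e$ for the uniform norm, such that, uniformly in $e$,
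\[
\Psi_e(x)=\Phi\bigl(xe+O(|x|^B)\bigr)\quad(x\text{ real}),\qquad \Psi_e'(\zeta)=D\Phi(0)e+O(|\zeta|).
\]
\end{lemma}
\begin{proof}
Let $\Phi_0(x)$ and $G_0(x)$ be the Taylor polynomials of degree $2B-1$ of $\Phi(xe)$ and $D\Phi(xe)$. Then $x^kG_0(x)^{-1}$ is smooth near $0$. For bounded $X\in\R^N$, the difference $\Phi(xe+x^BX)-\Phi_0(x)-x^BG_0(x)X$ is $x^{2B}$ times a smooth function. Therefore
\[
\Phi(xe+x^BX)=\Phi_0(x)+x^BG_0(x)\bigl(X+xF(x,X,e)\bigr)
\]
with $F$ smooth. Take $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. For $X$ in the unit ball of $W^{2,2}(\R,\R^N)$ put $\mathcal F(X)(t)=\chi(t)\,t\,F(\delta t,X(t),e)$. This map is bounded and Lipschitz into $W^{2,2}$, uniformly in $e$ and in small $\delta$.

Let $\mathcal H$ be the Hilbert transform. For small $\delta$, the contraction principle gives a solution of
\[
X=-\delta\re\mathcal F(X)-\delta\,\mathcal H\im\mathcal F(X)
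\]
that is continuous in $e$. Then $X+\delta\mathcal F(X)=i\delta(\im\mathcal F+i\mathcal H\im\mathcal F)$ extends to a holomorphic function $\xi$ on the upper half-plane, of class $C^1$ on its closure, with $|\xi|+|\xi'|\leq C\delta$. Set $\Psi_e(\zeta)=\Phi_0(\zeta)+\zeta^BG_0(\zeta)\xi(\zeta/\delta)$.
\end{proof}

In both applications, the first $n+1$ components of $\Psi_e$ will form a half-disc $\varphi$ with $\varphi(x)\in M$ for real $x$ and $\varphi'(0)=(b,-i)$. Writing $\zeta=x+iy$, we then have $\partial_y(\rho\circ\varphi)=-1+O(|\zeta|)$. So $\varphi(D_\delta^+)\subset\Omega$ after shrinking $\delta$.\medskip

From now until the end of the proof of Theorem~\ref{T:germ}, $M$ is pseudoconvex, \eqref{E:normal} holds, and $\Lambda$ is not flat. By (A), this covers the situation of that theorem. We first state the pointwise comparison.

\begin{lemma}\label{L:support}
There are $\epsilon,c>0$ and complex quadratic forms $Q_q,Q'_q$ on $\C^{n+1}$, smooth in $q\in M$ near $0$, with the following property. If $0\leq\mu\leq\Lambda(q)$, and $Y=(Z,W)$ satisfies $|Y|\leq\epsilon\mu$ and $q+Y\in\overline\Omega$, then
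\[
\re\Bigl[a(q)\Bigl(\mu\,(W+\beta(q)\cdot Z)+\mu\,Q_q(Y)+Q'_q(Y)\Bigr)\Bigr]\geq c\mu^2|Y|^2 .
\]
\end{lemma}
\begin{proof}
We may assume $\mu>0$. Put $u=\partial\rho_q(Y)=-\frac a2(W+\beta\cdot Z)$ and $\eta=-\rho(q+Y)$, so that $0\leq\eta\leq C|Y|$. Taylor's formula reads
\[
-\eta=2\re u+\re\rho''(Y)+E(Y)+O(|Y|^3),
\]
where $\rho''$ is a complex quadratic form and $E$ is the complex Hessian. The least eigenvalue of the Levi form is at least $c\mu$. Splitting $Y$ into a complex tangential vector and a multiple of $\partial_w$, we get
\[
E(Y)\geq c\mu|Z|^2-C|Z||u|-C|u|^2\geq c_1\mu|Y|^2-C_1|u|^2/\mu .
\]
Now $|u|^2=2(\re u)^2-\re u^2$, and $(\re u)^2\leq C(\eta|Y|+|Y|^4)$ by Taylor's formula. Hence
\[
\re\bigl[2u+\rho''(Y)+C_1u^2/\mu\bigr]\leq-\eta-c_1\mu|Y|^2+C\Bigl(\frac{\eta|Y|+|Y|^4}{\mu}+|Y|^3\Bigr).
\]
For small $\epsilon$ the right side is at most $-c_1\mu|Y|^2/2$. Multiply by $-\mu$, and take $Q=-\rho''/a$ and $Q'=-C_1u^2/a$.
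\end{proof}

We also need two facts about interpolation.

\begin{lemma}\label{L:interp}
\begin{enumerate}
\item Let $g\in C^j(I)$ be real-valued, with $|g^{(j)}|\geq c$ on a compact interval $I$. Then there are $x_1,\dots,x_j\in I$ such that $|g(x)|\geq\frac{c}{(j+1)!}\prod_i|x-x_i|$ on $I$.
\item Let $g\in C^k(\T)$ and $\zeta_1,\dots,\zeta_k\in\T$, with repetitions allowed. Then there is a holomorphic polynomial $h$ such that, on $\T$,
\[
|h|\leq C_k\|g\|_{C^k},\qquad|g-h|\leq C_k\|g\|_{C^k}\prod_i|\zeta-\zeta_i|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For {\it(1)}, fix $\eta>0$ and choose the $x_i$ to maximize
\[
\prod_{i<k}|x_i-x_k|\Big/\prod_i(|g(x_i)|+\eta).
\]
Let $x_0$ be a further point. Replacing $x_i$ by $x_0$ does not increase this quotient. So each term of the divided difference $\sum_{i=0}^jg(x_i)/\prod_{k\neq i}(x_i-x_k)$ has modulus at most $(|g(x_0)|+\eta)/\prod_{k\geq1}|x_0-x_k|$. The divided difference has modulus at least $c/j!$. Now let $\eta\to0$ along a sequence for which the points converge.

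For {\it(2)}, use Newton's interpolation formula. The operator $g\mapsto(g-g(\zeta_i))/(\zeta-\zeta_i)$ is bounded from $C^j(\T)$ to $C^{j-1}(\T)$, uniformly in $\zeta_i$.
\end{proof}

Give $z$ weight $1$ and $w,v$ weight $\tau$, and let $T_r(z,w)=(z/r,w/r^\tau)$. Let $\Lambda_0$ be the lowest nonzero weighted homogeneous part of $\Lambda$, and let $A$ be its weight. As $r\to0$,
\begin{equation}\label{E:scaling}
r^{-\tau}\rho\circ T_r^{-1}\longrightarrow\rho_0:=P(z)-\re w,\qquad r^{-A}\Lambda\circ T_r^{-1}\longrightarrow\Lambda_0,
\end{equation}
locally uniformly with all derivatives. In particular, $P$ is plurisubharmonic. Put $\Omega_0=\{\rho_0<0\}$.

For $b\in\C^n$, let $w_b$ be the polynomial with $w_b(1)=0$ and $\re w_b=P(b(1-\zeta))$ on $\T$. Define
\[
\psi_b(\zeta)=\bigl(b(1-\zeta),w_b(\zeta)\bigr),\qquad \lambda_b=\Lambda_0\circ\psi_b|_\T .
\]
Then $\lambda_b$ is a Laurent polynomial whose coefficients are polynomials in $b,\bar b$.

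\begin{lemma}\label{L:model}
There is a closed ball $\cB\subset\C^n$ with the following properties.
\begin{enumerate}
\item For $b\in\cB$, the function $\rho_0\circ\psi_b$ is negative in $\D$ and has nonzero normal derivative on $\T$, and $w_b'(1)<0$.
\item For $b\in\cB$ we have $\lambda_b\not\equiv0$, and the lowest power of $\zeta$ in $\lambda_b$ does not depend on $b$.
\item The map $(b,\zeta)\mapsto\psi_b(\zeta)$ is a local diffeomorphism at some interior point of $\cB\times\D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $b$ regular if $P|_{\C b}$ is not harmonic. Regular vectors form a dense open set. For such $b$, the function $\rho_0\circ\psi_b$ is subharmonic, is not harmonic, and vanishes on $\T$. Also, $w_b'(1)$ is real, because $\re w_b=O(|1-\zeta|^2)$ on $\T$. So {\it(1)} follows from the classical Hopf lemma.

Put $\varkappa(b)=-w_b'(1)$. Fix a regular $z$ and write $1-\zeta=te^{i\theta}$. By homogeneity,
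\begin{equation}\label{E:polar}
w_{z/(1-\zeta)}(\zeta)=t^{1-\tau}\bigl(\varkappa(ze^{-i\theta})e^{i\theta}+O(t)\bigr),
\end{equation}
where the bracket is smooth in $(t,\theta)$. Choose $z$ so that also $\Lambda_0(z,\cdot)\not\equiv0$, and let $\zeta\to1$ along $\T$. Then \eqref{E:polar} tends to infinity while its real part equals $P(z)$. So $\lambda_{z/(1-\zeta)}(\zeta)\neq0$ for $\zeta$ near $1$. Hence {\it(2)} holds on a small ball about a generic regular vector $b_0$.

Finally, the logarithm of \eqref{E:polar} has Jacobian $1-\tau+O(t)$ with respect to $(\log t,\theta)$. By homogeneity in $z$, this gives {\it(3)} at $(b_0,1-t)$ for small $t$.
\end{proof}

We now construct the almost stationary discs. It is essential that the order $l$ of the pole does not depend on the accuracy $N$. Write $\mathcal P_l=\zeta^{-l}\C[\zeta]$.

\begin{proposition}\label{P:discs}
There is an integer $l$ with the following property. For all $N,k\geq2$ and all sufficiently small $r>0$, there are holomorphic discs $\varphi=\varphi_{r,b}\in C^k(\overline\D)$, continuous in $b\in\cB$, such that:
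\begin{enumerate}
\item $\varphi(1)=0$, $\varphi(\T)\subset M$ and $\varphi(\D)\subset\Omega$;
\item $\|T_r\circ\varphi-\psi_b\|_{C^k}\leq Cr$;
\item in $C^k(\T)$, the entries of $\beta\circ\varphi$ lie within $Cr^N$ of $\mathcal P_l$, and the coefficients of $Q_\varphi$ and $Q'_\varphi$ lie within $Cr^{2A+1}$ of $\mathcal P_l$.
\end{enumerate}
The constant $C$ does not depend on $r$ or $b$.
\end{proposition}
\begin{proof}
We first work with formal power series in $r$ whose coefficients are Laurent polynomials. Consider series $\varphi=(z,w)=\sum_{j\geq1}r^j\varphi_j$, where the $\varphi_j$ are holomorphic polynomials vanishing at $1$. Call such a series a \emph{formal disc} if $\rho(\varphi)=0$. Since $dR(0)=0$, this equation determines $w$ from $z$, order by order. For the same reason, a series with $\rho(\varphi)=O(r^{j})$ agrees modulo $r^j$ with the formal disc having the same $z$-component. If $z=rb(1-\zeta)+O(r^2)$, then $w=r^\tau w_b+O(r^{\tau+1})$.

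Let $\varphi^0$ be the formal disc with $z=rb(1-\zeta)$. For a smooth function $g$, let $[g]$ be the part of $g(\varphi^0)$ of degree at most $A$ in $r$. Then
\[
[\det\cL]=(-2)^nr^A\lambda_b .
\]
Let $D\geq1$ bound the degrees in $\zeta^{\pm1}$ of $\lambda_b$, $[\beta]$, $[\partial\beta]$ and $[\adj\cL]$ for all $b$. Choose $l\geq4D$ so that, for $j<3A+2$, the coefficients of $r^j$ in $\beta$, $Q$ and $Q'$ along $\varphi^0$ belong to $\mathcal P_l$.

\smallskip
\noindent{\bf Claim.} For every $N\geq3A+2$ there is a formal disc $\varphi\equiv\varphi^0\pmod{r^{2A+2}}$ such that the coefficients of $r^j$, $j<N$, in $\beta(\varphi)$ belong to $\mathcal P_l^n$.
\smallskip

For $N=3A+2$, take $\varphi^0$. Suppose $\varphi$ works for $N$, and let $E$ be the coefficient of $r^N$ in $\beta(\varphi)$. The lowest power of $\zeta$ in $\zeta^{-3D}(1-\zeta^{-1})\lambda_b$ has exponent at least $-4D-1$. Long division, starting with the lowest powers, therefore gives
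\[
S\in\zeta^{-3D}(1-\zeta^{-1})\,\C[\zeta^{-1}]^n\quad\text{with}\quad E+(-2)^n\lambda_bS\in\mathcal P_l^n .
\]
Define $Y=(Z,W)$ on $\T$ by
\[
\bar Z=[\adj\cL]\,S,\qquad W=-[\beta]\cdot Z .
\]
Then $Z$ is a polynomial divisible by $\zeta^{2D}(1-\zeta)$, and $W$ is a polynomial divisible by $\zeta^D(1-\zeta)$.

Put $\varphi^+=\varphi+r^{N-A}Y$. Since $2(N-A)\geq N+1$, terms quadratic in $Y$ vanish modulo $r^{N+1}$. Since $W+\beta(\varphi)\cdot Z=O(r^{A+1})$, we have $\rho(\varphi^+)=O(r^{N+1})$ and, modulo $r^{N+1}$,
\begin{align*}
\beta(\varphi^+)&\equiv\beta(\varphi)+r^{N-A}\bigl([\partial\beta]\,Y+[\cL]\,\bar Z\bigr)\\
&\equiv\beta(\varphi)+r^{N-A}[\partial\beta]\,Y+r^N(-2)^n\lambda_bS .
\end{align*}
The term $[\partial\beta]Y$ is holomorphic in $\zeta$. So the formal disc with the same $z$-component as $\varphi^+$ works for $N+1$, and the claim follows. By {\it(2)} of Lemma~\ref{L:model}, each coefficient constructed is smooth in $b\in\cB$ and has degree in $\zeta$ bounded independently of $b$.

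We may assume $N\geq\max(3A+2,\tau+1)$. Truncate the disc of the claim modulo $r^N$, keep its $z$-component, and solve Bishop's equation
\[
v=\mathcal H_1R(z,v).
\]
Here $\mathcal H_1$ is the conjugation operator on $\T$, normalized to vanish at $1$. For small $r$, the right side is a contraction of the ball of radius $r$ in $W^{k+2,2}(\T)$, with Lipschitz constant $O(r)$. The truncated formal solution satisfies the equation up to $O(r^N)$. So the exact solution lies within $O(r^N)$ of it, and it depends continuously on $b$.

The holomorphic extension $\varphi$ of $(z,R(z,v)+iv)$ is attached to $M$ and vanishes at $1$. It satisfies {\it(2)} and {\it(3)} by Taylor's formula in $r$. Finally, by {\it(2)} and \eqref{E:scaling}, $r^{-\tau}\rho\circ\varphi\to\rho_0\circ\psi_b$ in $C^1(\overline\D)$, uniformly in $b$. Both functions vanish on $\T$, so {\it(1)} of Lemma~\ref{L:model} gives $\varphi(\D)\subset\Omega$.
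\end{proof}

Fix $\epsilon_0>0$ so small that the set
\[
\Gamma=\{(z,w): w\neq0,\ |\arg w|\leq\pi/4,\ |z|^\tau\leq\epsilon_0|w|\}
\]
lies in $\Omega_0$. It is invariant under the maps $T_r$, and by \eqref{E:scaling} it lies in $\Omega$ near $0$.

\begin{proposition}\label{P:infinite}
There is an integer $m>A$ with the following property. If $f=\id+V$ is a germ of a self-map of $\Omega$ at $0$ and $V(q)=O(|q|^m)$, then $V=O(|w|^j)$ as $\Gamma\ni(z,w)\to0$, for every $j$.
\end{proposition}
\begin{proof}
We first choose two constants, $\nu$ and $\vartheta$, that depend only on $M$.

Each $\lambda_b$ is a nonzero trigonometric polynomial of degree at most $D$. So the sum of the moduli of its derivatives of order at most $2D$ is bounded below on $\cB\times\T$. Let $\varphi$ be a disc from Proposition~\ref{P:discs}, with $k\geq2D$. Then $r^{-A}\Lambda\circ\varphi\to\lambda_b$ in $C^{2D}(\T)$ as $r\to0$. Hence $\T$ is a union of a fixed number of arcs, on each of which one derivative of $r^{-A}\Lambda\circ\varphi$ of order at most $2D$ is bounded away from zero.

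Apply {\it(1)} of Lemma~\ref{L:interp} on each arc. We obtain an integer $\nu$, independent of $N$ and $k$, and for small $r$ points $\zeta_1,\dots,\zeta_\nu\in\T$, depending on $\varphi$, such that on $\T$
\begin{equation}\label{E:mu}
\Lambda\circ\varphi\geq\mu:=c\,r^A\,\Pi,\qquad \Pi(\zeta)=\prod_{j=1}^\nu|\zeta-\zeta_j|^2 .
\end{equation}
Note that $\Pi\in\mathcal P_\nu$.

By {\it(3)} of Lemma~\ref{L:model} and Brouwer's theorem, there are a compact set $\mathcal N\subset\cB\times\D$ and a ball $B_0\subset\subset\Omega_0$ such that every continuous map on $\mathcal N$ close enough to $(b,\zeta)\mapsto\psi_b(\zeta)$ covers $B_0$. Choose a domain $\Omega_1\subset\subset\Omega_0$ containing $\overline{B_0}$ and $\Gamma_1=\Gamma\cap\{|w|=1\}$. By the two-constants theorem, there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{E:two}
\sup_{\Gamma_1}|g|\leq\bigl(\sup_{B_0}|g|\bigr)^\vartheta\quad\text{for all holomorphic $g$ on $\Omega_1$ with $|g|\leq1$.}
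\end{equation}
Put $d_K=(K+1)\nu+l+1$ for $K\geq1$, and fix
\begin{equation}\label{E:m}
m\geq3A+8\tau d_1/\vartheta .
\end{equation}

We prove by induction on $K$ that $V=O(|w|^{2d_K})$ in $\Gamma$. For $K=1$, this follows from $|q|\leq C|w|^{1/\tau}$ in $\Gamma$. Assume it for some $K$, and write $d=d_K$. Use Proposition~\ref{P:discs} with $N=K(m-A)$ and $k=\max(2d,4\nu,2D)$. Constants below may depend on $K$ and $f$, but not on $r$ or $b$.

The map $Y=(Z,W)=V\circ\varphi$ is bounded and holomorphic in $\D$. Almost everywhere on $\T$,
\begin{equation}\label{E:Y}
\varphi+Y\in\overline\Omega,\qquad |Y|\leq C(r|1-\zeta|)^m .
\end{equation}
By {\it(3)} of Proposition~\ref{P:discs} and {\it(2)} of Lemma~\ref{L:interp}, there are $\tilde\beta,\tilde Q,\tilde Q'$ with entries in $\mathcal P_l$, uniformly bounded on $\T$, such that
\[
|\tilde\beta-\beta\circ\varphi|\leq Cr^N|1-\zeta|^{2d},\qquad \|\tilde Q-Q_\varphi\|+\|\tilde Q'-Q'_\varphi\|\leq Cr^{2A+1}\Pi^2 .
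\]
Let $h$ be holomorphic in $\D$, with $|h|\leq C$ and $\im h=\arg a(\varphi)$ on $\T$. Define
\begin{equation}\label{E:s}
s=e^h\bigl(\mu\,(W+\tilde\beta\cdot Z)+\mu\,\tilde Q(Y)+\tilde Q'(Y)\bigr).
\end{equation}
Then $\zeta^{l+\nu}s$ is bounded and holomorphic in $\D$, and $|s|\leq C|Y|$ for $|\zeta|\geq1/2$.

Let $\Sigma=\{\zeta\in\T:|Y|>\epsilon\mu\}$. Outside $\Sigma$ we apply Lemma~\ref{L:support}, noting that $e^h/a(\varphi)$ is positive and bounded below, and that $r^{2A+1}\Pi^2\leq Cr\mu^2$. On $\Sigma$ we use only $|s|\leq C|Y|$. For small $r$ this gives, almost everywhere on $\T$,
\begin{equation}\label{E:pointwise}
\re s\geq c\mu^2|Y|^2-Cr^N|1-\zeta|^{2d}-C|Y|\mathbf 1_\Sigma .
\end{equation}

We integrate this against the weight
\[
\omega_t=\frac{\Pi^K}{|1-t\zeta|^{2d}}=\frac{\zeta^d\,\Pi^K}{(1-t\zeta)^d(\zeta-t)^d},\qquad 0<t<1 .
\]
By the choice of $d$, the only pole of $\omega_ts/\zeta$ in $\D$ is at $t$. Moving the contour to the circle $|\zeta-t|=(1-t)/2$, we find for $t$ near $1$ that
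\[
\Bigl|\int_\T\omega_t\,s\,|d\zeta|\Bigr|\leq C(1-t)^{1-2d}\sup_{|\zeta-t|=(1-t)/2}|Y| .
\]
On this circle $|\arg(1-\zeta)|\leq\pi/6$. The $w$-component of $\varphi'(1)$ is real because $\varphi$ is attached to $M$, and it is negative by {\it(2)} of Proposition~\ref{P:discs}. So, for fixed $r$, the disc $\varphi$ maps the circle into $\Gamma$ once $t$ is close to $1$. By the induction hypothesis, the integral tends to $0$ as $t\to1$.

It remains to integrate the two errors in \eqref{E:pointwise}. Since $|1-t\zeta|\geq|1-\zeta|/2$ on $\T$, the first contributes at most $Cr^N$. On $\Sigma$, \eqref{E:mu} and \eqref{E:Y} give $\Pi\leq Cr^{m-A}|1-\zeta|^m$. Since $(K+1)m\geq2d$, it follows that
\[
\omega_t|Y|\leq Cr^{K(m-A)}|1-\zeta|^{(K+1)m-2d}\leq Cr^N\qquad\text{on }\Sigma .
\]
Using $\omega_t\geq4^{-d}\Pi^K$ and letting $t\to1$, we conclude that
\[
\int_\T\Pi^{K+2}|Y|^2\,|d\zeta|\leq Cr^{K(m-A)-2A}\leq Cr^{K(m-3A)} .
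\]

Cauchy's formula for $Y\prod_j(\zeta-\zeta_j)^{K+2}$ now gives $|V(\varphi_{r,b}(\zeta))|\leq Cr^{K(m-3A)/2}$ for $(b,\zeta)\in\mathcal N$. By {\it(2)} of Proposition~\ref{P:discs}, the same bound holds for $V\circ T_r^{-1}$ on $B_0$. For small $r$, the map $V\circ T_r^{-1}$ is defined and bounded by $1$ on $\Omega_1$. So \eqref{E:two} and \eqref{E:m} show that, in $\Gamma$,
\[
V=O\bigl(|w|^{\vartheta K(m-3A)/(2\tau)}\bigr)=O\bigl(|w|^{4Kd_1}\bigr).
\]
Since $d_{K+1}\leq2Kd_1$, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:germ}]
Take $m$ from Proposition~\ref{P:infinite}, and write $f=\id+V$. Following Webster \cite{We}, lift $M$ by its complex tangent spaces:
\[
\Phi(z,v)=\bigl(z,\ R(z,v)+iv,\ \beta(z,v)\bigr)\in\C^{2n+1}.
\]
In the frame $L_j,\partial_v,\bar L_j$ on $M$, the matrix $D\Phi$ is block triangular, with diagonal blocks $I$, $R_v+i$ and $\cL$. So $\det D\Phi$ is a nonvanishing multiple of $\Lambda$.

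Let $k\leq A$ be the ordinary order of vanishing of $\Lambda$ at $0$. It is even, because $\Lambda\geq0$. Choose a closed ball $\cB'\subset\C^n$ such that the leading homogeneous part of $\Lambda$ is nonzero at $e=(b,-1)$ for all $b\in\cB'$. Apply Lemma~\ref{L:half} with $B=2k+2$, and write $\Psi_e=(\varphi_b,\tilde\beta)$. After shrinking $\delta$, the map $f$ is defined and bounded on $\varphi_b(D_\delta^+)$. The function $\tilde\beta$ is holomorphic in $D_\delta^+$ and equals $\beta\circ\varphi_b$ on the real interval.

Fix $b$ and put $Y=(Z,W)=V\circ\varphi_b$. For almost every small real $x$,
\[
\Lambda(\varphi_b(x))\geq\mu(x):=cx^k,\qquad|Y(x)|\leq C|x|^m\leq\epsilon\mu(x).
\]
Let $\tilde Q$ and $\tilde Q'$ be the Taylor polynomials of degree $2k$ in $x$ of $Q_{xe}$ and $Q'_{xe}$. They differ from $Q_{\varphi_b(x)}$ and $Q'_{\varphi_b(x)}$ by $O(|x|^{2k+1})$. Choose a bounded holomorphic $h$ on the upper half-plane with $\im h(x)=\arg a(\varphi_b(x))$ for small $x$, and define $s$ by \eqref{E:s}. Then $s$ is bounded and holomorphic in $D_\delta^+$, and Lemma~\ref{L:support} gives
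\[
\re s(x)\geq cx^{2k}|Y(x)|^2\quad\text{for almost every small }x .
\]
For small $y>0$ we have $\varphi_b(iy)\in\Gamma$. So $s(iy)=O(y^j)$ for every $j$, by Proposition~\ref{P:infinite}. The Local Hopf Lemma now shows that $Y=0$ almost everywhere on an interval. Hence $V\circ\varphi_b\equiv0$.

Finally, as $t\downarrow0$, the continuous maps $(b,\zeta)\mapsto t^{-1}\varphi_b(t\zeta)$ converge uniformly near $\cB'\times\{i\}$ in $\cB'\times\C$ to the local diffeomorphism $(b,\zeta)\mapsto(b\zeta,-i\zeta)$. By Brouwer's theorem, the half-discs cover an open set. Therefore $V\equiv0$.
\end{proof}

We turn to CR maps and drop the assumption of pseudoconvexity. The next lemma is a linear version of Ebenfelt's complete system \cite{Eb}, in which the coefficients may have poles of finite order. Below, $\partial^\alpha$ denotes a holomorphic derivative in $\C^{n+1}$.

\begin{lemma}\label{L:reflection}
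Suppose $M$ is holomorphically nondegenerate at $0$. Let $V$ be holomorphic in $\Omega$ near $0$, smooth up to $M$ and flat, and suppose $\id+V$ maps $M$ into $M$. Then there are an integer $k$, a smooth function $\sigma\geq0$ that is not flat, and a smooth matrix $\mathcal A$, such that the vector $J=(\partial^\alpha V_i)_{|\alpha|\leq2k,\ 1\leq i\leq n+1}$ satisfies
\[
\sigma\bar J=\mathcal AJ\qquad\text{on $M$ near $0$.}
\]
Moreover, all derivatives of $V$ vanish at every point of $M$ near $0$ where $\sigma\neq0$ and $J=0$.
\end{lemma}
\begin{proof}
On $M$ we have
\[
0=\rho(q+V)-\rho(q)=2\re\Bigl(\int_0^1\partial\rho(q+tV(q))\,dt\cdot V(q)\Bigr).
\]
Dividing by the last component of the integral gives
\begin{equation}\label{E:linear}
(\hat\beta,1)\cdot V=g\cdot\bar V,
\end{equation}
where $\hat\beta$ and $g$ are smooth and $\hat\beta-\beta$ is flat. By \eqref{E:minor}, there is $k$ such that some $n+1$ of the vectors $\bar L^\alpha(\hat\beta,1)$, $|\alpha|\leq k$, have a determinant $\Delta$ that is not flat. Also by \eqref{E:minor}, some entry $\cL_{i_0j_0}$ is not flat.

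Put $\sigma_0=|\Delta\cL_{i_0j_0}|^2$, and shrink $M$ once so that all these objects are defined on it. Let $\mathcal R$ be the ring of functions on $\{\sigma_0\neq0\}$ of the form $u/\sigma_0^j$ with $u\in C^\infty(M)$. It is closed under conjugation and differentiation, and $\Delta$ and $\cL_{i_0j_0}$ are units in it. Let $\cM_j$ be the $\mathcal R$-module spanned by the $\partial^\alpha V_i$ with $|\alpha|\leq j$.

Every complex vector field tangent to $M$ maps $\cM_j$ into $\cM_{j+1}$, and $\overline{\cM_j}$ into $\overline{\cM_{j+1}}$. Since the generators are CR functions,
\[
\bar L_i\cM_j\subset\cM_j,\qquad L_i\overline{\cM_j}\subset\overline{\cM_j}.
\]
Applying $\bar L^\alpha$ to \eqref{E:linear} and using Cramer's rule, we get $\cM_0\subset\overline{\cM_k}$. On holomorphic functions, each coordinate derivative agrees with a complex vector field tangent to $M$; this field is obtained by adding a multiple of $\partial_{\bar w}$. Therefore
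\begin{equation}\label{E:swap}
\cM_j\subset\overline{\cM_{j+k}},\qquad\overline{\cM_j}\subset\cM_{j+k}.
\end{equation}
In particular, $L^\alpha V_i\in\overline{\cM_k}\subset\cM_{2k}$ for \emph{every} $\alpha$.

\smallskip
\noindent{\bf Claim.} $\cM_j=\cM_{j-1}$ for all $j>2k$.
\smallskip

Fix such a $j$ and a component $V_i$. Let $\mathcal S$ be the set of forms $\pi(\xi_1,\dots,\xi_n,\eta)$ of degree $j$ over $\mathcal R$ such that $\pi(\partial_z,\partial_w)V_i\in\cM_{j-1}$, with the coefficients written on the left. This is an $\mathcal R$-module, and it is stable under applying $\bar L_{j_0}$ to the coefficients. Put $\chi=\xi-\beta\eta$. For $|\alpha|=j$, the form $\chi^\alpha$ is the principal symbol of $L^\alpha$, so it belongs to $\mathcal S$.

Suppose $e<j$ and $\eta^e\chi^\alpha\in\mathcal S$ for all $|\alpha|=j-e$. Applying $\bar L_{j_0}$ gives
\[
\eta^{e+1}\sum_{s=1}^n\cL_{sj_0}\,\partial_{\chi_s}\chi^\alpha\in\mathcal S .
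\]
Since $\cL_{i_0j_0}$ is a unit, a linear change of the variables $\chi$ over $\mathcal R$ turns $\sum_s\cL_{sj_0}\partial_{\chi_s}$ into a partial derivative. So this operator maps the forms of degree $j-e$ in $\chi$ onto those of degree $j-e-1$. By induction on $e$, the module $\mathcal S$ contains every form of degree $j$. This proves the claim.

Thus all derivatives of $V$ belong to $\cM_{2k}$. By \eqref{E:swap}, so do the entries of $\bar J$. Take for $\sigma$ a sufficiently high power of $\sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:flat}]
By (B), $V=H-\id$ extends holomorphically to one side of $M$, smoothly up to $M$. Replacing $w$ by $-w$ if necessary, we may assume that this side is $\Omega$. The extension is flat, so Lemma~\ref{L:reflection} applies.

Choose $e=(b,-1)$ at which the leading homogeneous part of $\sigma$ is nonzero. Then $\sigma(xe)=c_0x^j+O(|x|^{j+1})$, with $c_0>0$ and $j$ even. Choose $G\in GL_n(\C)$ with $b\in G\R^n$, and apply Lemma~\ref{L:half} to
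\[
\Phi(t,v)=\bigl(Gt,\ R(Gt,v)+iv\bigr),\qquad (t,v)\in\R^{n+1},
\]
whose Jacobian at $0$ is nonzero. With $B=j+2$, we get a half-disc $\varphi$ in $\Omega$ whose boundary values for real $x$ lie in $M$ and have coordinates $(z,v)=xe+O(|x|^{j+2})$.

Let $\mathcal A_0$ be the Taylor polynomial of degree $j$ of $x\mapsto\mathcal A(xe)$, and define
\[
s(\zeta)=J(\varphi(\zeta))^{\mathsf T}\,\mathcal A_0(\zeta)\,J(\varphi(\zeta)).
\]
This function is bounded and holomorphic, and it vanishes to infinite order at $0$. For real $x$, Lemma~\ref{L:reflection} gives
\[
s(x)=\bigl(c_0x^j+O(|x|^{j+1})\bigr)\,|J(\varphi(x))|^2 .
\]
By the Local Hopf Lemma, $J\circ\varphi=0$ on an interval about $0$. Since $\sigma(\varphi(x))\neq0$ for small $x\neq0$, every $(\partial^\alpha V)\circ\varphi$ vanishes on that interval, and hence on the half-disc. So $V$ vanishes to infinite order at a point of $\Omega$, and therefore $V\equiv0$ near $0$.
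\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:jet}]
Take $m$ from (C), and let $H_1,H_2$ have the same $m$-jet at $p$. The Taylor series of $H=H_2^{-1}\circ H_1$ is a formal holomorphic self-map of $(M,p)$ with the $m$-jet of the identity. By (C), this series is the identity. A hypersurface of finite commutator type at $p$ contains no complex hypersurface through $p$. So Theorem~\ref{T:flat} gives $H=\id$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:jet}]
As recalled after Definition~\ref{D:type}, finite D'Angelo type implies both hypotheses of Theorem~\ref{T:jet}.
\end{proof}

\end{document}
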